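\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Ed}{Ed}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Multiple disjunction for arcs]{Multiple disjunction for arcs\\ in three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Goodwillie and Klein proved multirelative connectivity estimates for spaces of smooth embeddings in every case except that of arcs in a $3$-manifold. We prove the estimates in that case, and we determine exactly how the comparison map there fails to be injective on components. As a consequence, for any compact $1$-manifold in any $3$-manifold, the components of the $k$th Taylor approximation to the embedding space are the $C_k$-equivalence classes of Goussarov and Habiro. For long knots this proves the conjecture of Budney, Conant, Scannell and Sinha.
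\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the case that Goodwillie and Klein left open in \cite{GK}.

Write $E(P,N)$ for the space of smooth embeddings of a compact manifold $P$ in an $n$-manifold $N$. Given disjoint submanifolds $Q_1,\dots,Q_r$ of $N$, put $Q_S=\bigcup_{i\in S}Q_i$ for $S\subset\underline r=\{1,\dots,r\}$. The spaces $E(P,N-Q_S)$ form an $r$-cube. The main theorem of \cite{GK} is that this cube is $(1-p+\sum_i(n-q_i-2))$-cartesian, where $p$ and $q_i$ are the handle dimensions, provided that we are not in the case
\[
n=3,\qquad p=q_1=\dots=q_r=1.
\]
In that case the predicted number is $0$. The prediction is thus an existence statement: embeddings of $P$ avoiding each proper subfamily of the $Q_i$, if joined by coherent isotopies, should all come from one embedding avoiding every $Q_i$. The surgery and concordance methods of \cite{GK} do not apply here, and their estimate by general position gives only $1-r$.

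Theorem \ref{A} below removes the exception. The corresponding uniqueness statement is false, and Theorem \ref{B} says precisely what the ambiguity is. Theorem \ref{C} translates the two results into a computation of the components of the Goodwillie--Weiss tower for knots, links and tangles.

\subsection{Conventions}

We use the conventions of \cite[\S1.1]{GK}. The source $P$ of an embedding is a compact triad $(P;\partial_0P,\partial_1P)$, and all embeddings extend a given embedding of $\partial_0P$ in $\partial N$. The triad has \emph{handle dimension} $\le p$ if it is a collar on $\partial_0P$ with handles of index $\le p$ attached. An \emph{arc} has both endpoints in $\partial_0$. A \emph{tangle} is a neat embedding of a compact $1$-manifold, and isotopies and homotopies of tangles fix the endpoints.

Embedding spaces have the $C^\infty$ topology. Restriction maps between them are fibrations, by isotopy extension. Corners are rounded as needed. The manifold $N$ need not be orientable or compact. Since a compact family of embeddings lies in a compact part of $N$, we may take $N$ compact when proving statements about cubes.

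A cube is \emph{$k$-cartesian} if the comparison map from its initial space to the homotopy limit of the others is $k$-connected \cite{Calc2}. In particular it is $0$-cartesian if that map is onto on $\pi_0$.

\subsection{The First Main Result}

\begin{bigthm}\label{A}
Let $N$ be a smooth $n$-manifold and let $r\ge1$. Let $Q_1,\dots,Q_r$ be disjoint compact triads in $N$, with $\partial_0Q_i=Q_i\cap\partial N$ and with handle dimensions $q_i$. Let $P$ be a compact triad of handle dimension $p$, with $\partial_0P$ embedded in $\partial N$ away from the $Q_i$. Then $E(P,N-Q_\bullet)$ is
\[
\Big(1-p+\sum_{i=1}^r(n-q_i-2)\Big)\text{-cartesian},
\]
for all values of $n$, $p$ and the $q_i$.
\end{bigthm}

What we have to prove is that the cube is $0$-cartesian when $n=3$ and $p=q_i=1$. All other cases are \cite[Theorem A]{GK}.

The other four main theorems of \cite{GK} are deduced from that one in \cite[\S\S1.3--1.6]{GK}, by arguments with no restriction on dimensions. So they too lose their exceptions. In the notation of that paper, with $\Sigma=\sum_i(n-q_i-2)$:

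\begin{cor}\label{forms}
In all dimensions, the $r$-cubes $E(Q_\bullet,N)$, $E(M-Q_\bullet,N)$ and $\mathcal I(D_\bullet)$ of \cite[Theorems B, C, D]{GK} are $(3-n+\Sigma)$-cartesian for $r\ge2$. The map $E(P,N-Q_\bullet)\to F(P,N-Q_\bullet)$ to the cube of mapping spaces is an $(n-2p-1+\Sigma)$-cartesian $(r+1)$-cube.
\end{cor}

\subsection{The Second Main Result}

Let $L$ be a tangle in a $3$-manifold $N$. A \emph{cylinder} for $L$ is an embedding $c\colon D^2\times I\to\Int N$ with $c^{-1}(L)=Z\times I$ for a finite set $Z\subset\Int D^2$. Given a pure braid $\beta$ on $Z$, the \emph{move} $(c,\beta)$ replaces $Z\times I$ by $\beta$. Let $\Gamma_1\supset\Gamma_2\supset\cdots$ be the lower central series of the pure braid group, with $\Gamma_1$ the whole group.

Suppose that each component of $L$ is given a color in $[k]=\{0,\dots,k\}$. Call the move \emph{Brunnian} if, for every $i\in[k]$, deleting the strands of color $i$ makes $\beta$ trivial.

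\begin{bigthm}\label{B}
Let $N$ be a $3$-manifold and let $k\ge1$. Let $Q_0,\dots,Q_k$ be finite unions of arcs, with distinct endpoints prescribed in $\partial N$, and give $Q_i$ the color $i$. Then
\[
\pi_0E(Q_{[k]},N)\longrightarrow\pi_0\holim_{S\subsetneq[k]}E(Q_S,N)
\]
is onto. Two tangles have the same image if and only if they are related by isotopies and Brunnian moves. The braids in these moves can be taken to lie in $\Gamma_k$.
\end{bigthm}

\begin{rem}
The number $0$ in the new case of Theorem \ref{A} is optimal for every $r$. Take $P,Q_1,\dots,Q_r$ to be vertical arcs in $D^2\times I$. Let $P$ trace out the iterated commutator $[x_1,[x_2,\dots,x_r]\cdots]$ of the meridians of the $Q_i$. This is a Brunnian move, and it changes the homotopy class of $P$ in the complement of $Q_{\underline r}$. So the cube is not $1$-cartesian.
\end{rem}

\subsection{A Formulation Using the Taylor Tower}\label{tower-intro}

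Let $\eta_k\colon E(M,N)\to T_kE(M,N)$ be the $k$th Taylor approximation of embedding calculus \cite{W,GW}.

Recall that \emph{$C_k$-equivalence} of tangles \cite{Gu,H1} is generated by isotopy and simple $C_k$-moves. Such a move is a band sum with a $(k+1)$-component iterated Bing double of the Hopf link; a $C_1$-move is a crossing change. The moves take place in balls, so they make sense in any $3$-manifold. We use two facts about them.
\begin{enumerate}
\item[(H1)] A simple $C_k$-move takes place in a ball that meets the tangle in $k+1$ simultaneously boundary-parallel arcs. If any one of these arcs is deleted, the move can be undone by an isotopy in the ball \cite[\S3 and \S7]{H1}.
\item[(H2)] A move $(c,\beta)$ with $\beta\in\Gamma_k$ preserves the $C_k$-equivalence class \cite[\S5]{H1}.
\end{enumerate}

\begin{bigthm}\label{C}
Let $N$ be a $3$-manifold and $M$ a compact $1$-manifold, with $\partial M$ embedded in $\partial N$. For every $k\ge1$, the map $\eta_k$ induces a bijection
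\[
\pi_0E(M,N)/C_k\ \cong\ \pi_0T_kE(M,N).
\]
\end{bigthm}

For long knots, $\pi_0\eta_k$ is a homomorphism from the monoid of knots to an abelian group \cite{BCKS}. By \cite[\S6]{H1}, the quotient map to $C_k$-equivalence classes is the universal additive invariant of type $\le k-1$. Moreover, two knots are $C_k$-equivalent exactly when all invariants of that type agree on them. So Theorem \ref{C} gives the conjecture of \cite{BCSS}:

\begin{bigcor}\label{D}
For long knots and every $k\ge 1$, the map $\pi_0\eta_k$ is a universal additive Vassiliev invariant of type $\le k-1$ over $\mathbb Z$. Two knots have the same image if and only if no invariant of type $\le k-1$, with values in any abelian group, distinguishes them.
\end{bigcor}

\subsection{Outline}

Theorem \ref{A} is proved by induction on $r$. We resolve $E(P,N)$ by enclosing the intersections of $P$ with $Q_r$ in small boxes. What happens inside a box is independent of the other $Q_i$. When $P$ misses $Q_r$, choosing a box amounts to choosing a chord from $P$ to $Q_r$. The chords form a new manifold of handle dimension one, and they have only $Q_1,\dots,Q_{r-1}$ to avoid, so the inductive hypothesis applies to them. A gluing property of $0$-cartesian cubes assembles these local statements.

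The gluing property is stated in \S\ref{cubes} and proved in the appendix. The induction occupies \S\S\ref{begin}--\ref{end}. In \S\ref{brunn} we prove a lemma about boundary-parallel tangles. In \S\ref{drill} we use Theorem \ref{A}, with one extra submanifold, to drill tunnels in $N$ until that lemma applies; this gives Theorem \ref{B}. Theorem \ref{C} is proved in \S\ref{tower}.

\subsection{History of the results}

The closest earlier work is that of Kosanovi\'c \cite{K}. She proved that $\pi_0\eta_k$ is onto when $M$ is a single arc and $N$ is compact and oriented. This covers the instances of the exceptional case that come from puncturing one arc. Her proof computes the layers of the tower and realizes their components by gropes.

The case $k=3$ of Corollary \ref{D} is in \cite{BCSS}. That $\pi_0\eta_k$ factors through $C_k$-equivalence was shown for classical long knots in \cite{BCKS}, and for a long knot in an oriented $3$-manifold in \cite{K}. Using work of Boavida de Brito and Horel \cite{BH}, Kosanovi\'c obtained Corollary \ref{D} over $\mathbb Q$, over the $p$-adic integers for $k\le p+2$, and over $\mathbb Z$ for $k\le7$. We do not use these results.

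Several ingredients below are adapted from elsewhere. Lemma \ref{brunnlem} is a version for colored tangles of the theorem of Miyazawa--Yasuhara \cite{MY} and Habiro \cite{H2} that a Brunnian link with $k+1$ components is $C_k$-trivial. Its proof follows the same idea of treating one component at a time. The gluing property is akin to the connectivity part of the van Kampen theorem of Brown and Loday \cite{BL}. Its proof uses Moore's algorithm for filling horns in a simplicial group, and the condition on cubes of sets that appears there is that of a higher extension \cite{EGV}. The resolution by boxes is in the style of \cite{GRW}. Lemma \ref{punct} follows \cite[\S2]{GW}.

\section{The Cubes}\label{cubes}

Fix a finite set $R$. An $R$-cube $X$ has spaces $X_S$ for $S\subset R$ and compatible maps $X_S\to X_T$ for $T\subset S$. Put $M_SX=\holim_{T\subsetneq S}X_T$, so that $M_\emptyset X$ is a point. A map of cubes $u\colon X\to Y$ has \emph{gap maps}
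\[
X_S\longrightarrow Y_S\times^h_{M_SY}M_SX .
\]
The gap map at $S$ is the comparison map of the $(|S|+1)$-cube obtained by restricting $u$ to the subsets of $S$.

Let $\mathcal D$ be a family of subsets of $R$ that is closed under passing to smaller sets. Adjoining its members one at a time, in order of size, shows the following:
\begin{equation}\label{tower-obs}
\parbox{0.8\textwidth}{$\holim_{\mathcal D}X\to\holim_{\mathcal D}Y$ is a finite composite of homotopy base changes of the gap maps at the members of $\mathcal D$.}
\end{equation}

\begin{defn}
The map $u$ is \emph{submersive} if its gap map at every nonempty $S$ is onto on $\pi_0$. It is \emph{equifibered} if $X_S\to Y_S\times^h_{Y_T}X_T$ is a weak equivalence whenever $T\subset S$.
\end{defn}

No condition is imposed at $S=\emptyset$, so a submersive map may miss components.

\begin{lem}\label{formal}
\begin{enumerate}
\item Equifibered maps are submersive, and so are composites of submersive maps.
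\item A map $X\to Y$ is submersive if and only if, for every nonempty $S$ and every $y\in Y_S$, the $S$-cube of homotopy fibers over $y$ is $0$-cartesian.
\item Let $u_\alpha\colon X^\alpha\to Y$ be submersive maps that together hit every component of $Y_\emptyset$. Let $v\colon Y\to Z$ be a map such that every $vu_\alpha$ is submersive. Then $v$ is submersive.
\item A filtered homotopy colimit of submersive maps is submersive.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The gap maps of an equifibered map at nonempty sets are weak equivalences. The gap map of $vu$ is that of $u$ followed by a base change of that of $v$.

(2) The gap map is a map over $Y_S$. On homotopy fibers over $y$ it induces the comparison map of the cube in question.

(3) For nonempty $S$ the functor $M_S$ preserves disjoint unions, so we may assume there is just one map $u\colon X\to Y$. All of its gap maps are onto on $\pi_0$, including the one at $\emptyset$. By \eqref{tower-obs}, so is $M_SX\to M_SY$. Hence for nonempty $S$ the composite
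\[
X_S\to Z_S\times^h_{M_SZ}M_SX\to Z_S\times^h_{M_SZ}M_SY
\]
is onto on $\pi_0$. It factors through the gap map of $v$.

(4) Filtered homotopy colimits commute with finite homotopy limits and with $\pi_0$.
\end{proof}

The next statement is proved in the appendix.

\begin{prop}[Gluing]\label{glue}
Let $B\leftarrow A\to C$ be submersive maps of $R$-cubes, with homotopy pushout $D$. Then $B\to D$ and $C\to D$ are submersive.
\end{prop}

\section{Beginning of the Main Proof}\label{begin}

We prove the following by induction on $r\ge1$.
\begin{quote}
$(*_r)$\quad For every $3$-manifold $N$, and all $P,Q_1,\dots,Q_r$ as in Theorem \ref{A} of handle dimension $\le1$, the cube $E(P,N-Q_\bullet)$ is $0$-cartesian.
\end{quote}
The case $r=1$ is general position. From now until the end of \S\ref{end}, let $r\ge2$ and assume $(*_j)$ for $1\le j<r$.

\subsection{Reduction to arcs}

Cases in which $P$ or some $Q_i$ has handle dimension $0$ are covered by \cite{GK}. The reductions of \cite[\S1.2]{GK} do not change $r$. They allow us first to thicken everything to codimension zero, then to treat $P$ one handle at a time, and finally to replace a handle by its core. So we may take $P$ to be an arc.

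We may also take $Q_r$ to be an arc. Indeed, if $Q_r=Q'\cup H$ with $H$ the last handle, then our $r$-cube is the composite of two maps of $(r-1)$-cubes
\[
E(P,N-Q_\bullet-Q_r)\to E(P,N-Q_\bullet-Q')\to E(P,N-Q_\bullet).
\]
The first is the $r$-cube belonging to $H$ in the closed complement of $Q'$. A composite of $0$-cartesian cubes is $0$-cartesian, so we may assume that $Q_r$ is a single handle. Removing a handle from $N$ or removing only its core gives equivalent embedding spaces.

Put
\[
Q=Q_r,\qquad R=\underline{r-1},\qquad X=E(P,N),\qquad X^\circ=E(P,N-Q).
\]
An open set $U\subset X$ determines an $R$-cube $U_\bullet$ with $U_S=U\cap E(P,N-Q_S)$. We write $U^\circ=U\cap X^\circ$. We shall prove:

\begin{prop}\label{main}
The inclusion $X^\circ_\bullet\to X_\bullet$ is submersive.
\end{prop}

The gap map of this inclusion at $R$ is the comparison map of the $r$-cube $E(P,N-Q_\bullet)$. So the proposition implies $(*_r)$.

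\subsection{Boxes}

A \emph{box} is an embedding $b\colon D^2\times I\to\Int N-Q_R$ with $b^{-1}(Q)=\{0\}\times I$. A \emph{box system} $V$ is a finite set of boxes with disjoint images, and $|V|$ denotes the union of the images. Box systems form a poset $\mathcal V$, in which $V'<V$ means that $V'\ne V$ and $|V'|\subset\Int|V|$. The empty system is the least element.

\begin{defn}
An embedding $f\in X$ is \emph{adapted} to $V$ if
\begin{enumerate}
\item $f(P)\cap Q\subset\Int|V|$, and
\item for each $b\in V$, the set $b^{-1}f(P)$ is the graph of a smooth path $I\to\Int D^2$.
\end{enumerate}
Let $U(V)\subset X$ be the set of such $f$.
\end{defn}

The paths in (2) may pass through $0$, but by (1) they do not begin or end there. The set $U(V)$ is open, and $U(\emptyset)=X^\circ$.

\begin{lem}\label{small}
For each $f\in X$ and each neighborhood $O$ of $K=f(P)\cap Q$, there is a system $V$ with $|V|\subset O$ to which $f$ is adapted.
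\end{lem}

\begin{proof}
Choose coordinates $(z,h)\in\mathbb R^2\times Q$ on a tubular neighborhood of $Q$. The points of $K$ at which $h$ has zero derivative along $f(P)$ form a closed set. At such a point $f(P)$ is not tangent to $Q$, so the point is isolated in $K$. Hence there are only finitely many of them. By tilting the level surfaces of $h$ near these points we may assume that there are none.

Near the compact set $K$, the curve $f(P)$ is now the graph of a smooth function $z=\gamma(h)$, defined on a neighborhood of $K$ in $Q$, whose zero set is $K$. Choose a small $\epsilon>0$, and then choose $\delta>0$ so small that $|\gamma(h)|<\epsilon$ whenever $\dist(h,K)\le\delta$. The set
\[
\{(z,h): |z|\le\epsilon,\ \dist(h,K)\le\delta\}
\]
is a finite disjoint union of boxes with the required properties.
\end{proof}

For a finite nonempty chain $\sigma$ in $\mathcal V$, put $U(\sigma)=\bigcap_{V\in\sigma}U(V)$. For a subposet $\mathcal W\subset\mathcal V$, let $Z(\mathcal W)$ be the cube
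\[
Z(\mathcal W)_S=\Big(\coprod_{\sigma\subset\mathcal W}U(\sigma)_S\times\Delta^\sigma\Big)\Big/\sim ,
\]
with the usual identifications along faces. This is the homotopy colimit of the $U(\sigma)_S$ over the poset of chains. Note that $Z(\{\emptyset\})=X^\circ_\bullet$.

\begin{lem}\label{resolve}
The projection $Z(\mathcal V)\to X_\bullet$ is a weak equivalence of cubes.
\end{lem}

\begin{proof}
We use the following theorem \cite[Theorem A.3.1]{Lu}. Suppose given a diagram of open subsets of a space such that, for each point, the indices of the sets containing that point span a subcategory with contractible nerve. Then the homotopy colimit of the diagram is weakly equivalent to the space.

For the point $f$, the nerve in question is the barycentric subdivision of the nerve of $\{V:f\in U(V)\}$. By Lemma \ref{small} this poset is nonempty, and any two of its elements have a common lower bound in it. So its nerve is contractible.
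\end{proof}

\section{The Localization Step}\label{local}

Fix a nonempty box system $V$. For $f\in U(V)$ let $\lambda(f)$ be the restriction of $f$ to $f^{-1}|V|$. This is a point of a space $\Loc(V)$ of \emph{local data}. A point of $\Loc(V)$ consists of disjoint closed intervals $J_b\subset\Int P$, one for each $b\in V$, together with embeddings of the $J_b$ onto graphs in the boxes whose endpoints are not on $Q$.

\begin{lem}\label{fib}
For each $S\subset R$, the map $\lambda\colon U(V)_S\to\Loc(V)$ is a fibration. Consequently, for any map $O\to\Loc(V)$, the projection
\[
O\times_{\Loc(V)}U(V)_\bullet\to U(V)_\bullet
\]
is equifibered.
\end{lem}

\begin{proof}
By isotopy extension, a point of $\Loc(V)$ can be carried to any nearby point by a diffeomorphism of $P$ and a diffeomorphism $\phi$ of $N$, both depending continuously on the nearby point. We can take $\phi$ to preserve $|V|$ and to be supported in a small neighborhood of the graphs. Since the graphs miss $Q_R$ and their endpoints miss $Q$, we can take $\phi$ to fix $\partial N$, $Q_R$ and $Q-\Int|V|$ pointwise. Such diffeomorphisms preserve $U(V)_S$, so they trivialize $\lambda$ locally.

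The pullbacks in the statement are therefore homotopy pullbacks. The last assertion follows because $O$ and $\Loc(V)$ do not depend on $S$.
\end{proof}

\begin{cor}\label{loc-cor}
If $\sigma$ is a chain of systems less than $V$, then the inclusion $U(\sigma\cup\{V\})_\bullet\to U(V)_\bullet$ is equifibered. In particular $U(V)^\circ_\bullet\to U(V)_\bullet$ is equifibered.
\end{cor}

\begin{proof}
If $f$ is adapted to $V$ and $V'<V$, then whether $f$ is adapted to $V'$ depends only on $\lambda(f)$.
\end{proof}

\section{The Chord Step}\label{chord}

This is where the inductive hypothesis is used.

\begin{lem}\label{chordlem}
For every nonempty box system $V$, the inclusion $U(V)^\circ_\bullet\to X^\circ_\bullet$ is submersive.
\end{lem}

\begin{proof}
Fix $g\in U(V)^\circ$. We construct an equifibered map $Y\to U(V)^\circ_\bullet$, with $g$ in the image of $Y_\emptyset$, whose composite with the inclusion is submersive. As $g$ is arbitrary, the lemma then follows from Lemma \ref{formal}(3).

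\emph{Construction.} Let $\nu$ be a closed tubular neighborhood of $Q$ that misses $g(P)$ and $Q_R$ and meets each box in $\epsilon D^2\times I$. Let $N^-$ be the closed complement of $\nu$, and put $W=|V|\cap N^-$. Each component of $W$ is an annulus times $I$, so $W$ is a collar on $\partial_0W=W\cap\nu\subset\partial N^-$.

Let $\hat P$ be a thin closed tubular neighborhood of $g(P)$ in $N^-$ that meets each box in a tube of horizontal disks around the graph. Put
\[
\Lambda=W\cup\hat P,\qquad \partial_0\Lambda=\Lambda\cap\partial N^- .
\]
We regard $\Lambda$ as an abstract triad, so it does not matter whether $\hat P$ meets $Q_R$. Let $Y_S$ be the fiber, over the inclusion of $W$, of the restriction map
\[
E(\Lambda,N^--Q_S)\to E(W,N^--Q_S).
\]
The base is weakly contractible because $W$ is a collar. Hence $Y_S\simeq E(\Lambda,N^--Q_S)$. The rule $y\mapsto y\circ g$ defines $Y\to U(V)^\circ_\bullet$, and it takes the inclusion of $\Lambda$ to $g$.

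\emph{This map is equifibered.} It factors through $Y'_S=\{f\in U(V)_S:\lambda(f)=\lambda(g)\}$. The inclusion $Y'\to U(V)^\circ_\bullet$ is equifibered by Lemma \ref{fib}. The map $Y\to Y'$ forgets a tubular neighborhood of the arcs outside the boxes, and forgets that they miss $\nu$ and not merely $Q$. The second operation is an equivalence. The homotopy fiber of the first is a space of normal framings with prescribed boundary values, which does not depend on $S$. So $Y\to Y'$ is equifibered.

\emph{The composite is submersive.} It can be written
\[
Y\xrightarrow{\ \simeq\ }E(\Lambda,N^--Q_\bullet)\xrightarrow{\ \rho\ }E(\hat P,N^--Q_\bullet)\to E(P,N^--Q_\bullet)\xrightarrow{\ \simeq\ }X^\circ_\bullet .
\]
The third arrow again forgets a tubular neighborhood and is equifibered. It remains to treat the restriction map $\rho$, and we use Lemma \ref{formal}(2).

Let $\emptyset\ne S\subset R$ and $e\in E(\hat P,N^--Q_S)$. Let $N'$ be the closed complement of $e(\hat P)$ in $N^-$. It contains the $Q_i$ for $i\in S$. The $S$-cube of fibers of $\rho$ over $e$ is equivalent to
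\[
E(C,N'-Q_\bullet),\qquad\text{where } C=\overline{W-\hat P},\quad \partial_0C=C\cap(\nu\cup\hat P).
\]
Since $g$ misses $Q$, the arcs $g(P)$ and $Q$ form a two-strand braid in each box. So each component of $C$ is a disk with two holes, times $I$, and its part of $\partial_0C$ is the boundary of the two holes, times $I$. A disk with two holes is a collar on its two inner circles with a single $1$-handle attached. This handle is the chord. Thus $C$ has handle dimension $\le1$. As $1\le|S|<r$, the cube of fibers is $0$-cartesian by $(*_{|S|})$.
\end{proof}

\section{End of the Main Proof}\label{end}

\begin{proof}[Proof of Proposition \ref{main}]
By Lemmas \ref{resolve} and \ref{formal}(4), it is enough to show that $X^\circ_\bullet\to Z(\mathcal W)$ is submersive for every finite $\mathcal W\subset\mathcal V$ containing $\emptyset$. We induct on the size of $\mathcal W$. For $\mathcal W=\{\emptyset\}$ the map is the identity.

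Otherwise, choose a maximal element $V\in\mathcal W$ and put $\mathcal W'=\mathcal W-\{V\}$. Let $A\subset Z(\mathcal W')$ be the union of the pieces
\[
U(\sigma\cup\{V\})_\bullet\times\Delta^\sigma ,
\]
where $\sigma$ runs through the nonempty chains in $\mathcal W$ that lie below $V$. A simplex having $V$ as a vertex is a cone with apex $V$. Therefore $Z(\mathcal W)$ is the double mapping cylinder of
\[
Z(\mathcal W')\longleftarrow A\longrightarrow U(V)_\bullet .
\]
We claim that both arrows are submersive.

The right arrow is a homotopy colimit of maps to $U(V)_\bullet$ that are equifibered by Corollary \ref{loc-cor}. Homotopy colimits commute with homotopy base change, so it is equifibered.

For the left arrow, consider the inclusion $j\colon U(V)^\circ_\bullet\to A$ of the piece with $\sigma=\{\emptyset\}$. Its source and target are both equifibered over $U(V)_\bullet$, so $j$ is equifibered.

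Moreover, $j$ hits every component of $A_\emptyset$. Indeed, each point of $A_\emptyset$ can be joined to a point $(f,V')$ lying over a vertex, with $f\in U(V')\cap U(V)$. By general position we can move $f$ within this open set until it misses $Q$. If $V'\neq\emptyset$, the edge from $V'$ to $\emptyset$ then joins our point to the image of $j$.

Finally, the composite of $j$ with the left arrow is
\[
U(V)^\circ_\bullet\to X^\circ_\bullet\to Z(\mathcal W').
\]
This is submersive, by Lemma \ref{chordlem} and the induction on $\mathcal W$. By Lemma \ref{formal}(3) the left arrow is submersive.

Proposition \ref{glue} now shows that $Z(\mathcal W')\to Z(\mathcal W)$ is submersive. Composing with $X^\circ_\bullet\to Z(\mathcal W')$ finishes the induction.
\end{proof}

This proves $(*_r)$ for all $r$, and with it Theorem \ref{A} and Corollary \ref{forms}.

\section{The Brunnian Step}\label{brunn}

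A tangle $L$ consisting of arcs is \emph{boundary-parallel} if there are disjoint disks, one for each arc, each bounded by that arc together with an arc in $\partial N$. For a colored tangle, $L_i$ denotes the part of color $i$. We write $\cong$ for isotopy.

\begin{lem}\label{brunnlem}
Let $L$ be a boundary-parallel tangle in a $3$-manifold $N$, colored by $[k]$ with $k\ge1$. Let $L'$ be a tangle homotopic to $L$ such that $L'-L'_i\cong L-L_i$ for every $i\in[k]$. Then $L'$ is obtained from $L$ by isotopies and Brunnian moves with braids in $\Gamma_k$.
\end{lem}

We need two observations about moves. An isotopy of $c$ through cylinders for $L$ does not affect the isotopy class of the result of $(c,\beta)$. We may assume that $Z$ lies on a diameter $\alpha$ of $D^2$. Then $c$ can be shrunk, through cylinders for $L$, into any neighborhood of its \emph{spine}, the arc $c(\alpha\times\{\frac12\})$.

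\begin{lem}\label{disjoint}
A sequence of moves and isotopies can be replaced, up to isotopy, by moves with the same colored braids along pairwise disjoint cylinders for the original tangle.
\end{lem}

\begin{proof}
Suppose that $L^1$ comes from $L$ by moves along disjoint cylinders $c_1,\dots,c_m$, and that $c$ is a cylinder for $L^1$. A braid can be straightened by a level-preserving diffeomorphism. Hence the image of each $c_j$ is also the image of a cylinder $c_j'$ for $L^1$.

By general position, isotope $c$ through cylinders for $L^1$ until its spine misses the spines of the $c'_j$. Shrink all these cylinders until they are disjoint. Then expand the $c'_j$ back to their original size by an ambient isotopy preserving $L^1$, and carry $c$ along. Now $c$ is disjoint from the $c_j$, so it is a cylinder for $L$. Induction on the number of moves completes the proof.
\end{proof}

For nonempty $J\subset[k]$, say that a move has \emph{type} $J$ if
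\begin{itemize}
\item all of its strands have colors in $J$;
\item deleting the strands of any one color in $J$ makes its braid trivial;
\item its braid lies in $\Gamma_{|J|-1}$, where $\Gamma_0$ means $\Gamma_1$.
\end{itemize}
A crossing change is a move whose type has one or two elements. A move of type $J$ can be undone by a move of type $J$.

\begin{lem}\label{cross}
Let $(c,\beta)$ be a move of type $J$ on $L$, and let $i\notin J$. Let $c'$ be obtained from $c$ by passing the spine once through $L_i$. Then the results of $(c,\beta)$ and $(c',\beta)$ differ by isotopy and a move of type $J\cup\{i\}$. The same holds in the presence of further moves along cylinders disjoint from these.
\end{lem}

\begin{proof}
Make the cylinder thin, and twist it locally about its spine so that $L_i$ is vertical at the moment of crossing. A slightly larger cylinder $\tilde c$ for $L$ then has strands $Z\cup\{z\}$, where $z$ has color $i$. Up to isotopy, $c$ and $c'$ are the composites of $\tilde c$ with $\iota\times\mathrm{id}$ and $\iota'\times\mathrm{id}$. Here $\iota,\iota'\colon D^2\to\Int D^2-\{z\}$ are embeddings fixing $Z$ and passing on opposite sides of $z$.

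If $z$ is ignored, $\iota$ and $\iota'$ are isotopic relative to $Z$. So they differ by a mapping class of $(D^2,Z\cup\{z\})$ that becomes trivial when $z$ is forgotten. In other words, they differ by a pure braid $x$ on $Z\cup\{z\}$ that becomes trivial when the strand $z$ is deleted.

Regard $\beta$ as a braid on $Z\cup\{z\}$ by means of $\iota$. The two moves are then $(\tilde c,\beta)$ and $(\tilde c,x\beta x^{-1})$. Their results differ by inserting $[x,\beta]$ near one end of $\tilde c$. This commutator lies in $\Gamma_{|J|}$. Deleting color $i$ kills $x$, and deleting a color in $J$ kills $\beta$, so in either case the commutator becomes trivial.

All of this takes place near the spine at the moment of crossing, so it does not interfere with other cylinders.
\end{proof}

\begin{proof}[Proof of Lemma \ref{brunnlem}]
We show by induction on $i=0,\dots,k+1$ that $L'$ is obtained from $L$ by isotopies and moves whose types contain every color less than $i$. The case $i=k+1$ is the lemma. The case $i=0$ holds because homotopic tangles differ by crossing changes.

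Assume the statement for some $i\le k$. By Lemma \ref{disjoint}, perform the moves along disjoint cylinders for $L$. Let $L^1$ be the result of performing only those whose types do not contain $i$. Then $L'$ differs from $L^1$ by moves whose types contain $\{0,\dots,i\}$. These moves become trivial when color $i$ is deleted, so
\[
L^1-L_i\cong L'-L'_i\cong L-L_i .
\]

Let $W$ be the union of the given disks for the arcs of $L_i$, so that $W\cap L=L_i$. The cylinders defining $L^1$ miss $L_i$, and we may assume that their spines meet $W$ transversely in finitely many points. Remove these points one at a time, by dragging the spine along an arc in $W$ and across $L_i$. Let $L^2$ be the result of the moves along the new cylinders, made thin enough to miss $W$. By Lemma \ref{cross}, $L^2$ differs from $L^1$ by isotopies and moves whose types contain $\{0,\dots,i\}$.

It remains to see that $L^2\cong L$. The dragging is an isotopy of cylinders for $L-L_i$, so
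\[
L^2-L_i\cong L^1-L_i\cong L-L_i .
\]
Both $L^2-L_i$ and $L-L_i$ miss $W$. Each disk of $W$ collapses to its arc in $\partial N$. Hence there is an embedding $N\to N-W$ that is the identity outside an arbitrarily small neighborhood of $W$. Composing with it turns an isotopy from $L^2-L_i$ to $L-L_i$ into one that avoids $W$, and therefore avoids $L_i$. So $L^2\cong L$.
\end{proof}

\section{The Drilling Step}\label{drill}

\begin{proof}[Proof of Theorem \ref{B}]
Surjectivity is part of Corollary \ref{forms}.

\emph{Brunnian moves preserve the image.} Let $(c,\beta)$ be a Brunnian move. For $S\subset[k]$, let $\mathcal B_S$ be the space of smooth pure braids on those points of $Z$ whose colors lie in $S$. Inserting braids along $c$ gives a map of cubes $\mathcal B_\bullet\to E(Q_\bullet,N)$. Configuration spaces of the disk are aspherical, so the components of each $\mathcal B_S$ are weakly contractible. Therefore
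\[
\pi_0\holim_{S\subsetneq[k]}\mathcal B_S=\lim_{S\subsetneq[k]}\pi_0\mathcal B_S .
\]
In this limit $\beta$ and the trivial braid have the same image, which proves the assertion.

\emph{The converse.} Suppose that $L$ and $L'$ have the same image. Use $L$ to identify each $Q_i$ with a submanifold of $N$. A path between the two images makes $L'$ into a point of the total homotopy fiber of $E(Q_\bullet,N)$ based at $L$. Take fibers of the restriction maps that forget $Q_0$. This identifies the total homotopy fiber with that of the $k$-cube
\[
S\mapsto E(Q_0,N-Q_S),\qquad S\subset\underline k,
\]
based at the inclusion of $Q_0$. After an isotopy, then, $L'$ agrees with $L$ on $Q_{\underline k}$, and $L'|Q_0$ underlies a point $\xi$ of the latter total fiber.

Choose a handle decomposition of the closed complement of a tubular neighborhood $L\times D^2$, relative to $L\times\partial D^2$, with handles in order of index. Let $N_1$ be the union of $L\times D^2$ with the handles of index $\le1$. Let $Q_{k+1}$ be the closed complement of $N_1$ in $N$. These have two properties.
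\begin{itemize}
\item Turning the remaining handles upside down shows that $Q_{k+1}$ has handle dimension $\le1$ relative to $Q_{k+1}\cap\partial N$.
\item The tangle $L$ is boundary-parallel in $N_1$. Indeed, the attaching disks of the $1$-handles can be moved off $L\times\{1\}\subset L\times\partial D^2$, and then $L\times[0,1]$ provides the required disks.
\end{itemize}

Apply Theorem \ref{A} to $P=Q_0$ and $Q_1,\dots,Q_{k+1}$. It says that the map of $k$-cubes
\[
E(Q_0,N_1-Q_\bullet)\simeq E(Q_0,N-Q_{k+1}-Q_\bullet)\longrightarrow E(Q_0,N-Q_\bullet)
\]
is a $0$-cartesian $(k+1)$-cube. So it is onto on $\pi_0$ of total homotopy fibers, and we may assume that $\xi$ comes from the cube for $N_1$. This changes $L'$ only by an isotopy.

Now $L'$ lies in $N_1$. For each $i\in\underline k$, the point $\xi$ provides an isotopy from $L'|Q_0$ to $L|Q_0$ in $N_1-Q_{\underline k-\{i\}}$. Thus, inside $N_1$, the tangles $L$ and $L'$ are homotopic, and they become isotopic when any color $i\ge1$ is deleted. They become equal when color $0$ is deleted. Lemma \ref{brunnlem}, applied in $N_1$, completes the proof.
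\end{proof}

\section{Extension to the Taylor Tower}\label{tower}

Let $M$, $N$ and $k$ be as in Theorem \ref{C}. We use two properties of the functor $V\mapsto T_kE(V,N)$ on open sets $V\subset M$ containing $\partial M$ \cite[\S\S5, 6, 10]{W}.
\begin{enumerate}
\item[(T1)] The map $\eta_k\colon E(V,N)\to T_kE(V,N)$ is a weak equivalence if $V$ is the disjoint union of a collar of $\partial M$ and at most $k$ open intervals.
\item[(T2)] For any family of at least $k+1$ disjoint closed subsets $A_i$ of $V$ missing $\partial M$, the cube $T_kE(V-A_\bullet,N)$ is $\infty$-cartesian.
\end{enumerate}

Choose disjoint sets $A_0,\dots,A_k\subset\Int M$. Each is to be a finite disjoint union of closed intervals that meets every component of $M$. Put
\[
\mathcal H=\holim_{\emptyset\ne S\subset[k]}E(M-A_S,N).
\]
By (T2), $\eta_k$ factors up to homotopy as
\[
E(M,N)\to\mathcal H\to\holim_{\emptyset\ne S\subset[k]}T_kE(M-A_S,N)\simeq T_kE(M,N).
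\]

\begin{lem}\label{punct}
The map $\mathcal H\to T_kE(M,N)$ is bijective on $\pi_0$.
\end{lem}

\begin{proof}
For nonempty $S$, the set $V=M-A_S$ is a collar together with finitely many open intervals. For a set $J$ of these intervals, let $V_J$ be the union of the collar with the members of $J$. Consider the map of cubes $E(V_\bullet,N)\to T_kE(V_\bullet,N)$.

If $|J|\le k$, its gap map at $J$ is a weak equivalence, by (T1). If $|J|>k$, the target face is $\infty$-cartesian by (T2). The source face is $|J|$-cartesian, by \cite[Theorem B]{GK} with $n=3$ and all handle dimensions zero. So in this case the gap map is $|J|$-connected. By \eqref{tower-obs}, the map $E(V,N)\to T_kE(V,N)$ is $(k+1)$-connected.

The poset of nonempty subsets of $[k]$ has a $k$-dimensional nerve. Taking homotopy limits over it therefore lowers connectivity by at most $k$. So the map in the statement is $1$-connected.
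\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Replace each $M-A_S$ by its closure, which does not change the homotopy types of the embedding spaces. The cube $E(M-A_\bullet,N)$ then fibers over its last space. The cube of fibers over an embedding $e$ is equivalent to
\begin{equation}\label{fibercube}
S\mapsto E(A_{[k]-S},N'),
\end{equation}
where $N'$ is the closed complement of a regular neighborhood of the image of $e$. This is a cube of the kind considered in Theorem \ref{B}. It is $0$-cartesian for every $e$, so $E(M,N)\to\mathcal H$ is onto on $\pi_0$. By Lemma \ref{punct}, so is $\eta_k$.

Suppose that $f$ and $f'$ have the same image in $\pi_0T_kE(M,N)$. By Lemma \ref{punct} they have the same image in $\pi_0\mathcal H$. So $f'$ underlies a point of the total homotopy fiber of $E(M-A_\bullet,N)$ based at $f$. This is also the total homotopy fiber of \eqref{fibercube}, with $e$ the restriction of $f$. After an isotopy, therefore, $f'$ agrees with $f$ outside $A_{[k]}$, and the two resulting tangles in $N'$ have the same image under the map of Theorem \ref{B}. By that theorem they differ by isotopies and moves with braids in $\Gamma_k$. By (H2), $f$ and $f'$ are $C_k$-equivalent.

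Conversely, let $f'$ be obtained from $f$ by a simple $C_k$-move in a ball $B$. Give the $k+1$ arcs in $B$ different colors. Any two tangles in a ball with the same endpoint data are homotopic. So by (H1) and Lemma \ref{brunnlem}, the move is a composite of isotopies and Brunnian moves in $B$.

We are free to choose the $A_i$. Let $A_i$ consist of a slight enlargement of the $i$th arc, together with further intervals that $f$ maps outside $B$. Then we can arrange that $B\subset N'$. By Theorem \ref{B}, the two tangles have the same image in $\pi_0$ of the punctured homotopy limit of \eqref{fibercube}. Hence $f$ and $f'$ have the same image in $\pi_0\mathcal H$, and so in $\pi_0T_kE(M,N)$.
\end{proof}

\section{Appendix: The Gluing Property}\label{appendix}

We prove Proposition \ref{glue}, beginning with a discrete analogue.

A \emph{graph} has a set $O$ of vertices, a set $\Ed$ of oriented edges, a source map $s\colon\Ed\to O$, and a free involution on $\Ed$ that reverses edges. Maps of graphs preserve this structure. Let $\Mor$ be the set of morphisms in the fundamental groupoid of the graph, with object set $O$. It too has a source map $s\colon\Mor\to O$.

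For cubes of sets or of simplicial sets, the \emph{strict} gap maps are defined using limits in place of homotopy limits.

\begin{lem}\label{sets}
Let $G$ be an $R$-cube of graphs. If the strict gap maps of $s\colon\Ed\to O$ are surjective at all nonempty subsets, then so are those of $s\colon\Mor\to O$.
\end{lem}

\begin{proof}
It suffices to treat the gap map at $R=\{1,\dots,m\}$. Write $d_i$ for the maps of the cube that delete the index $i$, and write $x_T$ for the image of an element $x$ at the subset $T$.

Let $v\in O_R$. Let $\tilde G_S$ be the universal cover of $G_S$ based at $v_S$. It is a tree whose vertices are the morphisms with source $v_S$, and it is rooted at the identity. These trees form a cube.

\emph{Step 1.} For each $i\in R$ there are root-preserving maps of graphs
\[
\tau_S\colon\tilde G_S\to\tilde G_{S\cup\{i\}},\qquad S\subset R-\{i\},
\]
which are natural in $S$ and satisfy $d_i\tau_S=\mathrm{id}$.

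We construct them by induction on $|S|$, and within $\tilde G_S$ by working outward from the root. Let $e$ be an edge pointing away from the root, with source $x$, and suppose that $\tau_S(x)$ has been defined compatibly with the earlier choices. Consider the edges
\[
e_T\quad(T\subset S)\qquad\text{and}\qquad\tau_T(e_T)\quad(T\subsetneq S).
\]
They form a compatible family indexed by the proper subsets of $S\cup\{i\}$, and their sources are the images of $\tau_S(x)$.

An edge of a covering graph is the same thing as a vertex of the cover together with an edge downstairs that starts at its image. So the hypothesis at $S\cup\{i\}$ provides an edge with source $\tau_S(x)$ that maps to this family. Take it to be $\tau_S(e)$. This also defines $\tau_S$ on the other endpoint of $e$, with the required compatibilities.

\emph{Step 2.} Let $g_j\in\Mor_{R-\{j\}}$ have source $d_jv$, with $d_ig_j=d_jg_i$ for $i\neq j$. We must find $g\in\Mor_R$ with source $v$ such that $d_jg=g_j$ for all $j$.

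Suppose that $g_1,\dots,g_{i-1}$ are identities. Put $h=\tau_{R-\{i\}}(g_i)$, a morphism with source $v$. Then $d_ih=g_i$. For $j<i$ we have
\[
d_jh=\tau(d_jg_i)=\tau(d_ig_j),
\]
which is an identity because $\tau$ preserves roots.

Replace $v$ by the target of $h$, and replace each $g_j$ by $g_j\circ(d_jh)^{-1}$. This gives a new problem of the same kind, in which the first $i$ morphisms are identities. A solution $g'$ of the new problem gives the solution $g'\circ h$ of the old one. After $m$ such steps all the $g_j$ are identities, and an identity solves the problem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{glue}]
We work with cubes of simplicial sets, in the Reedy model structure whose fibrations are the maps with all strict gap maps Kan fibrations. We may assume that $B$ and $C$ are fibrant and that $A\to B\times C$ is a fibration. Then $A\to B$ and $A\to C$ are fibrations, and their strict gap maps compute their gap maps. At nonempty subsets these are Kan fibrations that are onto on $\pi_0$, so they are surjective on vertices.

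For each $S$ and each simplicial degree, form the bipartite graph with vertex set $B_S\sqcup C_S$ and with one unoriented edge for each element of $A_S$. Thus
\[
O=B\sqcup C,\qquad \Ed=A\sqcup A .
\]
The cube $O$ is fibrant. The map $s\colon\Ed\to O$ is a fibration whose strict gap maps at nonempty subsets are surjective on vertices.

Taking fundamental groupoids in each degree gives a cube of simplicial groupoids, with objects $O$ and morphisms $\Mor$. A graph is weakly equivalent to the nerve of its fundamental groupoid. Hence the realizations of the nerves form a model for the homotopy pushout $D$, and $O\to D$ is the inclusion of the objects.

\emph{The map $s\colon\Mor\to O$ is a submersive fibration.} Fix a horn $\Lambda^m_j\subset\Delta^m$, and put $H=\{0,\dots,m\}-\{j\}$. Define an $(R\sqcup H)$-cube of graphs as follows. Its value at $S\sqcup I$ is the simplicial graph at $S$, evaluated on the face of $\Delta^m$ spanned by $I\cup\{j\}$.

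For $I\ne\emptyset$, the faces spanned by $I'\cup\{j\}$ with $I'\subsetneq I$ make up the horn at $j$ in that face. So surjectivity of the strict gap map at $S\sqcup I$ is the lifting property, against this horn, of the original strict gap map at $S$. For $I=\emptyset$ it is surjectivity of the original strict gap map on vertices.

The hypothesis of Lemma \ref{sets} therefore holds for this cube. Its conclusion at $S\sqcup H$, for all horns and all $S$, says that $s\colon\Mor\to O$ is a fibration. Its conclusion at $S\sqcup\emptyset$, for $S\neq\emptyset$, then says that $s$ is submersive.

\emph{The map $s$ is a homotopy base change of $O\to D$.} Let $\mathcal N_p$ be the simplicial set of strings of $p$ composable morphisms, so that $|\mathcal N|=D$. Put $\mathcal P_p=\mathcal N_{p+1}$, and map $\mathcal P$ to $\mathcal N$ by forgetting the last object. The inclusion of the identities is a weak equivalence $O\to|\mathcal P|$ over $D$.

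Because we have groupoids, $\mathcal P_p\to\mathcal N_p$ is the pullback of the Kan fibration $s$ along any one of the vertex maps $\mathcal N_p\to O$. So every simplicial operator gives a homotopy cartesian square. By \cite[Proposition 1.6]{Se}, it follows that
\[
\Mor=\mathcal P_0\longrightarrow \mathcal N_0\times^h_{|\mathcal N|}|\mathcal P|\simeq O\times^h_DO
\]
is a weak equivalence. All of this is natural in $S$.

Every component of $D_S$ contains a vertex $v$ of $O_S$. The $S$-cube of homotopy fibers of $O\to D$ over $v$ is equivalent to the $S$-cube of fibers of $s$ over $v$. The latter is $0$-cartesian if $S\ne\emptyset$. By Lemma \ref{formal}(2), the map $O\to D$ is submersive. The inclusions of $B$ and $C$ in $O$ are equifibered, and the proposition follows.
\end{proof}

\end{document}
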